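\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\cR}{\mathcal R}

\title[Compactness and noncompactness]{Compactness and noncompactness for
constant $Q$ curvature on locally conformally flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every closed locally conformally flat manifold of dimension $n\ge5$ other
than the round sphere, the conformal metrics with $Q$-curvature $1$ and a given
lower bound on the scalar curvature form a compact set. An integral lower bound
is enough. We also show that the bound cannot be dropped: there is a closed
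locally conformally flat $8$-manifold carrying conformal metrics with
$Q$-curvature $1$ and arbitrarily large volume.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge5$, with
scalar curvature $R$ and Schouten tensor $A$, and put $J=R/(2(n-1))$. The
$Q$-curvature and the Paneitz--Branson operator are
\[
Q[g]=\tfrac{n-4}2\bigl(-\Delta J-2|A|^2+\tfrac n2J^2\bigr),\qquad
P[g]=\Delta^2+\operatorname{div}\bigl((4A-(n-2)Jg)\nabla\bigr)+Q[g].
\]
The metric $g_u=u^{4/(n-4)}g$ has $Q$-curvature $1$ exactly when
\begin{equation}\label{eq}
P[g]u=u^p,\qquad u>0,\qquad p=\tfrac{n+4}{n-4}.
\end{equation}

Suppose that $(M,g)$ is locally conformally flat and not conformal to the round
sphere. Schoen \cite{Sc} proved that the unit volume conformal metrics of
constant scalar curvature then form a compact set. Qing and Raske \cite{QR1}
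proved compactness for the solutions of \eqref{eq} with $R[g_u]>0$. They assumed
that the Yamabe and Paneitz constants are positive and that the Poincar\'e
exponent is less than $\frac{n-4}2$; see also \cite{HR,QR2}. After the maximum
principles of Gursky--Malchiodi \cite{GM} and Hang--Yang \cite{HY}, Li and Xiong
\cite{LX} proved compactness of the full solution set whenever the Yamabe
constant is positive. In that case $R[g_u]>0$ is automatic \cite{Li}. For metrics
that are not locally conformally flat, and for higher orders, see
\cite{LX,GKW,MP}. The compactness theorems for positive $Q$-curvature in these
three papers assume that the operator is invertible with positive Green function.

This leaves the question whether the analogue of Schoen's theorem holds for
\eqref{eq} on all closed locally conformally flat manifolds. We show that the
three assumptions of \cite{QR1} on the manifold can be removed and that
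$R[g_u]>0$ can be weakened to a lower bound, but that the unconditional statement
is false.

The positive result rests on a local estimate which needs no sign condition on
$\Delta u$.

\begin{theorem}\label{harnack}
Let $n\ge5$. Every smooth positive solution of $\Delta^2u=u^p$ in
$B_3\subset\R^n$ satisfies
\[
\Bigl(\sup_{B_1}u\Bigr)\Bigl(\inf_{B_2}u\Bigr)^{\frac{n-2}2}\le C(n).
\]
\end{theorem}

Jin and Xiong \cite{JX} bound $\sup u\cdot\inf u$ for the corresponding local
integral equation when its remainder term is positive with bounded logarithmic
gradient. We follow their use of moving spheres, but our remainder has no sign.

\begin{theorem}\label{compact}
Let $(M,g)$ be a closed locally conformally flat manifold of dimension $n\ge5$,
not conformal to the round sphere. Let $q>n/2$ and $K\ge0$. For each $l$ there is
a constant $C_l$ such that $\|u\|_{C^l(M)}+\|1/u\|_{C^l(M)}\le C_l$ for every
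solution of \eqref{eq} with
\begin{equation}\label{lower}
\int_M\bigl(R[g_u]+K\bigr)_-^q\,dv_{g_u}\le K .
\end{equation}
In particular this applies to all solutions with $R[g_u]\ge-K$.
\end{theorem}

Here $f_-=\max(-f,0)$. A precompact family of metrics satisfies \eqref{lower} for
some $K$, so the condition is also necessary. Our main theorem says that it is
not automatic.

\begin{theorem}\label{main}
There is a closed locally conformally flat manifold $(M^8,g)$ with a sequence of
smooth positive solutions $u_k$ of \eqref{eq} such that
\[
\operatorname{vol}(M,g_{u_k})\to\infty,\qquad \min_Mu_k\to0,\qquad
\max_Mu_k\cdot\min_Mu_k\to\infty .
\]
It is a connected sum of $S^1\times N^7$, with $N$ hyperbolic, and finitely many
copies of $\R P^8$.
\end{theorem}

The blow-up takes place in a flat ball. So in dimension $8$ the exponent in
Theorem \ref{harnack} cannot be replaced by $1$, and the local $H^2$ estimate
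left open in the introduction of \cite{LX} fails. We construct examples only for
$n=8$, where the equation is cubic. We do not know whether \eqref{lower} can be
dropped in any other dimension.

The examples of Wei and Zhao \cite{WZ} for $n\ge25$ are of a different kind; see
also \cite{CS}. They use infinitely many perturbations of the round metric, and
their Weyl tensor is not zero. Flat conformal structures have only finitely many
moduli, so all our solutions must come from finitely many conditions. We choose
the structure so that $Pw=w^3$ has a degenerate nonnegative solution $w$ with a
single zero, which has order six along a line and order two across it. We then
place $k$ bubbles on that line, for infinitely many $k$. The gluing follows the
usual pattern for connected sums \cite{Jo,Ly}, and the use of the number of
bubbles as the large parameter goes back to Wei and Yan \cite{WY}. A related local
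phenomenon was found by Wei, Yang and Yang \cite{WYY}: a positive solution need
not be superharmonic near a nonremovable isolated singularity.

Theorems \ref{harnack} and \ref{compact} are proved in Section 2. Section 3
constructs $M$ and $w$. Section 4 reduces the addition of bubbles to a problem in
finite dimensions. In Section 5 we solve that problem and prove positivity.

\section{A Harnack inequality and compactness}

Let $\Gamma(x)=\gamma|x|^{4-n}$ be the fundamental solution of $\Delta^2$. It is
positive and superharmonic. In this section
$f_\lambda(y)=(\lambda/|y|)^{n-4}f(\lambda^2y/|y|^2)$ is the Kelvin transform.

\begin{proof}[Proof of Theorem \ref{harnack}]
Testing the equation with a high power of a cutoff function and using H\"older's
inequality gives $\int_{B_{5/2}}u^p\le C$. Hence $\mu=\inf_{B_2}u\le C$. By
interior estimates for biharmonic functions, for $\bar x\in B_{3/2}$,
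\begin{equation}\label{rep}
u=\Gamma*(u^p1_{B_{1/2}(\bar x)})+h,\qquad
\Delta^2h=0\ \text{ and }\ |\Delta h|\le C\ \text{ in }B_{1/4}(\bar x).
\end{equation}

Suppose that the theorem fails along a sequence, whose index we omit. Let $\bar x$
maximize $(\frac32-|x|)^{(n-4)/2}u(x)$ on $B_{3/2}$, and put
\[
\Lambda=u(\bar x),\qquad \varepsilon=\Lambda^{-2/(n-4)},\qquad
v(y)=\Lambda^{-1}u(\bar x+\varepsilon y),\qquad |y|\le D=\tfrac1{2\varepsilon}.
\]
Then $\Lambda\mu^{(n-2)/2}\to\infty$. A subsequence of $v$ converges in
$C^4_{loc}$ to a nonnegative entire solution $v^\infty$ with $v^\infty(0)=1$. By
\eqref{rep} it is superharmonic, hence positive. By Lin's classification
\cite{Ln} it is a standard bubble, so $v^\infty=O(|y|^{4-n})$.

Put $\nu=\mu/\Lambda$ and $\kappa=\varepsilon^2/\Lambda$, so that $v\ge\nu$. Since
$\kappa\nu^{-(n-2)/(n-4)}=(\Lambda\mu^{(n-2)/2})^{-2/(n-4)}\to0$, there are radii
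with
\[
R_1^{4-n}=o(\nu),\qquad R_1=o(R_2),\qquad \kappa R_2^2=o(\nu).
\]
These imply $R_1\to\infty$ and $R_2=o(D)$. Fix $\lambda_1>0$, on which constants
may now depend, and let $\theta(y)=1-(\lambda/|y|)^{n-4}$. We claim that far along
the sequence, for all $\lambda\le\lambda_1$,
\begin{equation}\label{claim}
v\ge v_\lambda\text{ on }B_D\setminus B_\lambda\quad\Longrightarrow\quad
v-v_\lambda\ge\nu\theta/8\text{ on }B_D\setminus B_\lambda .
\end{equation}

For $|y|\ge R_1$ this is clear, as $v_\lambda\le C|y|^{4-n}=o(\nu)$. Let
$\lambda<|y|\le R_1$ and set
\[
U=\Gamma*\bigl(v^p1_{B_\lambda}+v_\lambda^p1_{\R^n\setminus B_\lambda}\bigr),\qquad
f=(v^p-v_\lambda^p)1_{B_{4R_1}\setminus B_\lambda}\ge0,\qquad W=v-U-\Gamma*f .
\]
Then $U_\lambda=U$ and $U\le C|y|^{4-n}$. The function $W$ is the sum of the
rescaled $h$, the potential of a nonnegative function on
$B_D\setminus B_{4R_1}$, and $-\Gamma*(v_\lambda^p1_{\R^n\setminus B_D})$. So $W$
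is biharmonic in $B_{4R_1}$ and $\Delta W\le C\kappa$ in $B_{R_2}$. On
$\partial B_{R_2}$ we have $W\ge\nu/2-C\|f\|_1R_2^{4-n}$. Therefore
\[
\widetilde W=W+\psi,\qquad \psi=C\|f\|_1R_2^{4-n}+C\kappa(R_2^2-|y|^2),
\]
is superharmonic and at least $\nu/2$ in $B_{R_2}$, and is biharmonic in
$B_{4R_1}$. The interior estimate and the mean value inequality give
$|\nabla\widetilde W|\le C\widetilde W/R_1$ in $B_{R_1}$. Every $C^1$ function
satisfies
$|\phi-\phi_\lambda-\theta\phi|\le2\lambda\theta\sup_{B_{R_1}}|\nabla\phi|$ at $y$.
Applying this to $\widetilde W$ and $\psi$ we obtain
\begin{equation}\label{Wlow}
W-W_\lambda\ge\theta\bigl(\nu/4-C\|f\|_1R_2^{4-n}\bigr).
\end{equation}
Next, $\Gamma*f-(\Gamma*f)_\lambda$ is the integral of $f(z)$ against
\[
\gamma|y-z|^{4-n}-\gamma\Bigl(|y-z|^2+
\lambda^{-2}(|y|^2-\lambda^2)(|z|^2-\lambda^2)\Bigr)^{\frac{4-n}2}\ge0 .
\]
If $2\lambda\le|z|\le4R_1$, the second summand in the bracket is at least
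$c\theta(y)|y-z|^2$, so the kernel is at least $c\theta(y)R_1^{4-n}$. Also
$\int_{B_{2\lambda}}f\le C$. As $R_1=o(R_2)$, this absorbs the negative term in
\eqref{Wlow} up to $o(\nu)\theta$, and \eqref{claim} follows.

The hypothesis of \eqref{claim} holds for small $\lambda$, because $v$ is positive
and $C^1$. It is a closed condition, and by \eqref{claim} it is open. So it holds
for $\lambda_1$. In the limit,
$\liminf_{|y|\to\infty}|y|^{n-4}v^\infty(y)\ge\lambda_1^{n-4}$ for every
$\lambda_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
We may assume that \eqref{eq} has a solution. By elliptic regularity it is enough
to bound $u$ and $1/u$.

If the Yamabe constant is positive, the existence of a conformal metric with
$Q>0$ implies that $P[g]$ is invertible with positive Green function
\cite[Theorem 1.1]{HY}. Under these conditions \cite[Theorem 1.1]{LX} bounds $u$
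and $1/u$ for all solutions on a locally conformally flat manifold other than the
sphere.

If the Yamabe constant is zero, take $g$ scalar flat. Then $Q[g]\le0$ and
$\int u^p=\int Q[g]u\le0$, which is impossible.

If it is negative, take $g$ with $R[g]\le-1$ and write $g_u=e^{2f}g$. Then
\begin{equation}\label{scal}
2(n-1)\Delta f+(n-1)(n-2)|\nabla f|^2+1\le H:=\bigl(K+(R[g_u]+K)_-\bigr)e^{2f}.
\end{equation}
On $E=\{f<-T\}$, $T>0$, condition \eqref{lower} gives
$\|H\|_{L^q(E,g)}\le Ce^{-(2-n/q)T}$. Take a regular value $-T$ of $f$ with
$T\in[T_0,T_0+1]$, where $T_0$ is large and independent of $u$. Since
$\int_E\Delta f\ge0$, integration of \eqref{scal} gives
$|E|+\int_E|\nabla f|^2\le|M|/2$. By Poincar\'e's inequality $\zeta=(f+T)_-$ is
bounded in $L^2$. Moreover $-2(n-1)\Delta\zeta\le H1_E$ weakly, and $q>n/2$, so
$\zeta$ is bounded. Thus $u\ge c>0$. Theorem \ref{harnack}, applied in finitely
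many conformal charts, gives $u\le C$.
\end{proof}

\section{A degenerate nonnegative solution}

From now on $n=8$, so that $g_u=ug$ and the equation is $Pu=u^3$. The bubble of
mass $a>0$ on $\R^8$ is
\begin{equation}\label{bubble}
U^a(x)=\frac{\gamma a}{(\lambda^2+|x|^2)^2},\qquad
\lambda^2=\frac{\gamma a}{\sqrt{1920}},\qquad
\Delta^2U^a=(U^a)^3,\qquad \int(U^a)^3=a .
\end{equation}
It is nondegenerate \cite{LW}: the finite energy kernel of $\Delta^2-3(U^a)^2$ is
spanned by $\partial_aU^a$ and the $\partial_{x_i}U^a$. On $S^8$ these are the
first spherical harmonics.

Our manifolds will have an isometric involution $\iota$ and a point $o$ with flat
coordinates $(s,y)\in\R\times\R^7$ in which $\iota(s,y)=(s,-y)$. \emph{Invariant}
means $\iota$-invariant. An invariant function $f$ has a \emph{sextic zero} at $o$
if
\[
\partial_s^if(o)=0\quad(0\le i\le5),\qquad \partial_s^6f(o)>0,\qquad
\nabla_y^2f(o)>0 .
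\]
As $f$ is even in $y$, near $o$ we then have, with positive $c$ and $c_6$,
\begin{equation}\label{sextic}
f(s,0)=c_6s^6+O(|s|^7),\qquad \partial_s^2f(s,0)\ge cs^4,\qquad
f(s,y)\ge f(s,0)+c|y|^2 .
\end{equation}

\begin{proposition}\label{back}
There are a closed locally conformally flat $(M^8,g)$, with $\iota$ and $o$ as
above, and a smooth invariant solution of $Pw=w^3$ such that:
\begin{enumerate}
\item $w>0$ on $M\setminus\{o\}$, and $w$ has a sextic zero at $o$;
\item the invariant kernel of $L=P-3w^2$ is spanned by a function $\varphi$ with
$\varphi(o)=1$ and $\kappa:=-\int w\varphi^3>0$.
\end{enumerate}
\end{proposition}

We first solve a linear problem on a product. Let $N$ be the quotient of
hyperbolic $7$-space by a torsion-free principal congruence subgroup of the
orthogonal group of $x_1^2+\dots+x_7^2-\sqrt2x_0^2$ over $\Z[\sqrt2]$. It is
closed \cite{Bo}. Changing the signs of $x_2,\dots,x_7$ induces an involution
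$\iota_N$. In upper half space coordinates it is $(\varrho,z)\mapsto(\varrho,-z)$
near $o_N=(1,0)$. Put
\[
X=(\R/\tfrac\pi2\Z)\times N,\qquad \iota(t,\cdot)=(-t,\iota_N\,\cdot),\qquad
o=(0,o_N).
\]
The product metric is locally conformally flat, and
$(s,y)=(\varrho\cos t-1,\varrho\sin t,z)$ is a conformal chart at $o$. Its Paneitz
operator is $P=(\partial_t^2+\Delta_N)^2+20\partial_t^2+16\Delta_N+64$. If
$-\Delta_Nf=\mu f$, then $P$ multiplies $e^{i\omega t}f$ by
\begin{equation}\label{symbol}
\bigl(\mu+(\omega-4)(\omega+2)\bigr)\bigl(\mu+(\omega+4)(\omega-2)\bigr).
\end{equation}
For $\omega\in4\Z$ this vanishes only at $(\omega,\mu)=(\pm4,0)$ and $(0,8)$. So
the invariant kernel of $P$ has a basis $e_0=\cos4t,e_1,\dots,e_m$, where
$e_1,\dots,e_m$ are eigenfunctions of $N$ with eigenvalue $8$. Possibly $m=0$.

Let $\mathcal G$ be the finite group generated by $t\mapsto-t$,
$t\mapsto t+\pi/4$ and $\iota_N$. Let $\mathcal T$ be a thin closed tubular
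neighborhood of $\{t=\pm\pi/8\}$.

\begin{lemma}\label{model}
There is a smooth invariant function $h$ on $X$, positive except for a sextic zero
at $o$, with $\int he_0^3<0$, such that $\sigma=Ph$ is $\mathcal G$-invariant,
positive in the interior of $\mathcal T$, and zero elsewhere.
\end{lemma}

\begin{proof}
Extend $\cos2t-\frac{\sqrt2}4\cos4t$ from $|t|\le\pi/8$ with period $\pi/4$. Its
derivative on that interval is $2\sin2t\,(\sqrt2\cos2t-1)$. So the extension is
$C^2$, and its minimum is positive, nondegenerate, and attained only on
$\frac\pi4\Z$. Applying $P$ gives $24\sqrt2$ times the Dirac masses at
$\frac\pi8+\frac\pi4\Z$. Mollifying with a narrow even kernel, we get an even
$\pi/4$-periodic function $\psi\ge\psi(0)>0$ such that $P\psi$ is positive in the
interior of $\mathcal T$ and zero elsewhere.

Choose an $\iota_N$-invariant function $f$ on $N$ which is positive except for a
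sextic zero at $o_N$. By density we may take it to be a finite sum $\sum f_\mu$ of
invariant eigenfunctions, since only finitely many linear conditions must hold
exactly. Let $P_\mu$ be $P$ with $\Delta_N$ replaced by $-\mu$. For $\mu\ne8$ it is
invertible on $\pi/4$-periodic functions by \eqref{symbol}. Its Green function
with pole $0$ is even, and is analytic and not identically zero on $(0,\pi/4)$.
Hence there is a smooth even $\pi/4$-periodic $\psi_\mu$ with $\psi_\mu(0)=1$ and
$P_\mu\psi_\mu$ supported in the interior of $\mathcal T$. For $\mu=8$ take
$\psi_\mu=1$. For small $\varepsilon>0$ put
\[
h=\psi-\psi(0)e_0+\varepsilon\sum\psi_\mu f_\mu
\ \ge\ (\psi(0)-C\varepsilon)(1-\cos4t)+\varepsilon f .
\]
Equality holds at $t=0$. Translation by $\pi/4$ changes the sign of $e_0$, so
$\int he_0^3=-\psi(0)\int e_0^4<0$. The other assertions follow from the
construction.
\end{proof}

We now replace $\sigma$ by point masses. Here and below we make the metric flat
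near finitely many points by invariant conformal changes, and transform functions
accordingly without changing notation. Choose smooth invariant $\beta_0,\dots,\beta_m$
with $\int\beta_le_{l'}=\delta_{ll'}$, supported in two small balls away from
$\mathcal T$, $o$ and $\{t=\pi/4\}$. For an invariant measure $\sigma'$ on
$\mathcal T$, the problem
\begin{equation}\label{border}
Ph'=\sigma'+\sum c_l\beta_l,\qquad \int\beta_lh'=\int\beta_lh
\end{equation}
has a unique invariant solution $(h',c)$. We have
\[
c_l=-\int e_l\,d\sigma',\qquad
\partial_s^ih'(o)=\int G_i\,d(\sigma'-\sigma)\quad(0\le i\le5),
\]
where $G_i$ is invariant, $\int\beta_lG_i=0$, and
$PG_i-(-\partial_s)^i\delta_o$ is a combination of the $\beta_l$.

The functions $e_l,G_i$ are linearly independent on $\mathcal T$. Indeed, by
analyticity a combination that vanishes there vanishes off $o$ and the two balls.
Near $o$ it is then a distribution supported at $o$. A nonzero polynomial in
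$\partial_s$ is not divisible by $\Delta^2$, so the $G_i$ do not occur. Then
neither do the $e_l$.

Cut $\mathcal T$ into small cells. In each cell, use Carath\'eodory's theorem to
replace $\sigma$ by finitely many positive point masses. Do this without changing
the total mass, or the integrals of the $\mathcal G$-averages of the $e_l$, the
$G_i$ and their pairwise products. Averaging over $\mathcal G$ gives a measure
$\sigma'=\sum A_j^0\delta_{\xi_j}$ with $A_j^0>0$. For it $c=0$, and the solution
$h^0$ of \eqref{border} has $\partial_s^ih^0(o)=0$ for $i\le5$. The Gram matrix of
the $e_l,G_i$ is unchanged, so they are linearly independent on $\{\xi_j\}$.

As the cells shrink, $h^0\to h$ in $L^1$ and smoothly off $\mathcal T$. The Green
kernel of \eqref{border} is continuous with values in $\R\cup\{+\infty\}$, so
truncating it shows that $h^0\ge h-o(1)$ uniformly. We fix cells so small that
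$h^0$ is positive except for a sextic zero at $o$ and $\int h^0e_0^3<0$. By
$\mathcal G$-invariance,
\begin{equation}\label{orth}
\sum_j(A_j^0)^2e_0(\xi_j)e_l(\xi_j)=0\qquad(l\ge1).
\end{equation}

We need one more parameter. Replace $dt^2$ by $(1+\tau\chi_0(t))^2dt^2$, where
$\chi_0\ge0$ is an even bump function supported near $\pi/4$. For $\tau$ near $0$
and invariant weights $A$ near $A^0$, let $h_{A,\tau}$, $c(A,\tau)$ solve
\eqref{border} in this metric with $\sigma'=\sum A_j\delta_{\xi_j}$. Define
invariant functions $e_l^\tau$ and a symmetric matrix $\Lambda^0(\tau)$ by
\[
Pe^\tau_{l'}=\sum_l\Lambda^0_{ll'}\beta_l,\qquad \int\beta_le^\tau_{l'}=\delta_{ll'} .
\]
For $l\ge1$ we have $e_l^\tau=e_l$, so only
$\Lambda^0_{00}=\int e_0^\tau Pe_0^\tau$ can be nonzero. Its derivative at
$\tau=0$ is a positive multiple of that of the eigenvalue
$(\omega^2-4)(\omega^2-16)$, where $2\pi/\omega$ is the length of the circle. This
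derivative is not zero. Consequently
\begin{equation}\label{Theta}
\Theta(A,\tau)=\bigl(c(A,\tau),\ (\partial_s^ih_{A,\tau}(o))_{i\le5},\
\Lambda^0_{00}(\tau)\bigr)
\end{equation}
vanishes at $(A^0,0)$ and has surjective differential there.

Next we turn each point mass into a projective space. The involution acts freely
on $\{\xi_j\}$. Take flat coordinates $x$ centered at each $\xi_j$, and cutoffs
$\chi_j$ in these charts equal to $1$ near $\xi_j$, all compatible with $\iota$.
Let $r$ be a positive function on $X\setminus\{\xi_j\}$ equal to $|x|$ near each
$\xi_j$. For small $\eta>0$ let $\rho_j$ be the scale $\lambda$ of
$U^{\eta A_j}$. It is comparable to $\rho=\sqrt\eta$. Let $\Omega$ be the
complement of the balls $\{|x|<\rho_j\}$, and form $M$ by identifying antipodal
points on each boundary sphere.

The free involutions $I_j(x)=-\rho_j^2x/|x|^2$ give $M$ a flat conformal structure
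on which $\iota$ acts. Put $K_ju=(\rho_j/|x|)^4u\circ I_j$. A function $u$ on
$\Omega$ defines a smooth tensor $ug$ on $M$ exactly when its extension by
$u=K_ju$ is smooth. We work with such functions, for which $P$ is the Paneitz
operator of $M$ by conformal covariance. Note that $K_j$ fixes $U^{\eta A_j}$. The
estimates below are uniform for $(A,\tau)$ near $(A^0,0)$.

\begin{lemma}\label{neck}
Let $u$ be invariant, with $|u|\le C\eta r^{-4}$ on $\Omega$ and
$|u-U^{\eta A_j}|\le C\eta$ near $\xi_j$. For small $\eta$ and bounded invariant
$f$, the problem
\[
(P-3u^2)v=f+\sum c_l'\beta_l\ \text{ on }M,\qquad \int\beta_lv=q_l
\]
has a unique invariant solution, and
$\sup r|v|+|c'|\le C(\sup r^5|f|+|q|)$.
\end{lemma}

\begin{proof}
The problem has index zero, so it suffices to prove the estimate. If it fails,
there is a sequence with $\eta\to0$ for which the left side is $1$ and the data
tend to $0$. Singularities of size $O(|x|^{-3})$ are removable. So the limit on
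$X\setminus\{\xi_j\}$ solves the homogeneous form of \eqref{border} on $X$. Hence
it vanishes and $c'\to0$.

The supremum is therefore attained where $r\to0$, and we rescale by this value of
$r$. If $r/\rho\to\infty$, we obtain a nonzero biharmonic function on
$\R^8\setminus\{0\}$ bounded by $|x|^{-1}$, which is impossible. Otherwise we
obtain a nonzero solution of the equation linearized at a bubble. It is fixed by
the rescaled $K_j$ and is $O(|x|^{-1})$ at infinity. On $S^8$ its two
singularities are removable, and it becomes a first spherical harmonic which is
even under the antipodal map. This too is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{back}]
Near $\xi_j$ write $h_{A,\tau}=A_j\Gamma+h_j$ with $h_j$ biharmonic, and set
\[
\tilde u=\eta h_{A,\tau}+\sum_j\chi_j\bigl(U^{\eta A_j}-\eta A_j\Gamma+\eta K_jh_j\bigr).
\]
Near $\xi_j$ this equals $U^{\eta A_j}+\eta(h_j+K_jh_j)$, so it is smooth on $M$.
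Moreover
\[
\Bigl|P\tilde u-\tilde u^3-\eta\sum c_l(A,\tau)\beta_l\Bigr|
\le C(\eta^3r^{-8}+\eta^2)\le C\eta\rho\,r^{-5}.
\]
Since $r^3|\tilde u|\le C\rho$, Lemma \ref{neck} and the contraction principle give
a smooth invariant $u$ with $\int\beta_l(u-\tilde u)=0$ and
\[
|u-\tilde u|\le C\eta\rho/r,\qquad Pu-u^3=\eta\sum\hat c_l\beta_l,\qquad
\hat c=c(A,\tau)+O(\rho).
\]
In particular $u/\eta\to h_{A,\tau}$ smoothly away from the $\xi_j$. Also $u>0$ on
$\{r\le r_0\}$ for a fixed $r_0>0$, since $u\ge c\eta r^{-4}-C\eta$ there.

Use Lemma \ref{neck} to define $\varphi_l$ and a matrix $\Lambda$ by
\[
(P-3u^2)\varphi_{l'}=\sum_l\Lambda_{ll'}\beta_l,\qquad
\int\beta_l\varphi_{l'}=\delta_{ll'} .
\]
The invariant kernel of $P-3u^2$ is $\{\sum z_l\varphi_l:\Lambda z=0\}$. The
functions $\tilde e_l=e_l^\tau+\sum\chi_jK_je_l^\tau$ are smooth on $M$ and satisfy
$P\tilde e_{l'}=\sum\Lambda^0_{ll'}\beta_l+O(\eta^2)$. As $r^5u^2\le C\rho$, the
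lemma gives $|\varphi_l-\tilde e_l|\le C\rho/r$. So near $\xi_j$ both $\varphi_l$
and $\tilde e_l$ equal $e_l^\tau(\xi_j)+O(r+\rho/r)$, while
$u=\eta A_j\Gamma\cdot(1+O(r+\rho/r))$. Since $\Gamma^2=\gamma^2r^{-8}$, there is
$c_1>0$ with
\begin{equation}\label{matrix}
\Lambda_{ll'}=\int\varphi_{l'}(P-3u^2)\tilde e_l
=\Lambda^0_{ll'}-c_1\eta^2|\log\eta|\sum_jA_j^2e_l^\tau(\xi_j)e_{l'}^\tau(\xi_j)
+O(\eta^2).
\end{equation}
Thus the block $l,l'\ge1$ is negative definite, of size $\eta^2|\log\eta|$. Its
Schur complement is $\hat\Lambda=\Lambda^0_{00}(\tau)+O(\eta^2|\log\eta|)$.

For fixed $\eta$ the map
\[
(A,\tau)\mapsto\bigl(\hat c,\ (\eta^{-1}\partial_s^iu(o))_{i\le5},\ \hat\Lambda\bigr)
\]
is continuous, by uniqueness and elliptic estimates. As $\eta\to0$ it tends
uniformly to $\Theta$. Restrict it to an affine subspace through $(A^0,0)$ on which
$d\Theta$ is bijective. By Brouwer degree it has zeros tending to $(A^0,0)$.

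At such a zero, with $\eta$ small, $w=u$ solves $Pw=w^3$ and satisfies (1). The
invariant kernel is spanned by one function
$\varphi=\varphi_0+\sum_{l\ge1}z_l\varphi_l$, and $z_l\to0$ by \eqref{orth} and
\eqref{matrix}. So $\varphi(o)\to e_0(o)>0$. By dominated convergence
$\eta^{-1}\int w\varphi^3\to\int h^0e_0^3<0$. Fix a small $\eta$, normalize
$\varphi$, and pass to a smooth invariant metric in the conformal class which is
unchanged near $o$.
\end{proof}

\section{Chains of bubbles}

The manifold and $w$ are now fixed. We write $\ls$ for inequality up to a constant
independent of the large integer $k$, and $\|\cdot\|_q$ for the $L^q$ norm. Given
a constant $C_0$, let $\mathcal P$ be the convex set of
$(a,s,b)\in\R^k\times\R^k\times\R$ with
\begin{equation}\label{P}
a_i>\frac{k^{-20}}{C_0},\quad \sum a_i<C_0k^{-18},\quad
s_{i+1}-s_i>\frac{k^{-11/4}}{C_0},\quad |s_i|<C_0k^{-7/6},\quad 0<b<C_0k^{-9}.
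\end{equation}
Let $U_i$ be the bubble of mass $a_i$ centered at $(s_i,0)$. Its scale satisfies
$k^{-10}\ls\lambda_i\ls k^{-9}$. Fix an invariant cutoff $\chi$ in the flat chart,
equal to $1$ near $o$, and put $S=\chi\sum U_i$. Define
\[
F_1(a,s,b)=\kappa b^3+\gamma\sum_{i<j}\frac{a_ia_j}{|s_i-s_j|^4}
+\sum_ia_i\,(w-b\varphi)(s_i,0).
\]

\begin{proposition}\label{red}
For large $k$ there is a smooth function $F$ on $\mathcal P$ with
\begin{equation}\label{C1}
|\partial_{a_i}(F-F_1)|+a_i^{-1}|\partial_{s_i}(F-F_1)|\ls k^{-13},\qquad
|\partial_b(F-F_1)|\ls k^{-22},
\end{equation}
such that each critical point of $F$ gives a smooth solution of $Pu=u^3$ with
\begin{equation}\label{point}
|u-(S+w-b\varphi)|\ls k^{-9}S+k^{-18}.
\end{equation}
\end{proposition}

\begin{proof}
All functions are invariant. Let $r_i$ be the distance to $(s_i,0)$, put
$d=k^{-11/4}/(4C_0)$, and let $D_i=\{r_i<d\}$. We shall use
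\begin{gather*}
w\ls k^{-7}+r_i^2,\qquad \sum_{j\ne i}U_j\ls k^{-7}\text{ on }D_i,\qquad
S\ls k^{-7}\text{ off }\textstyle\bigcup D_i,\\
\|\chi U_i\|_{4/3}+\|U_i^2\|_{4/3}\ls a_i,\qquad
\|U_i\|_{L^2(\operatorname{supp}\chi)}\ls k^{-17},\qquad
\|U_i\|_{L^4(\R^8\setminus D_i)}\ls k^{-12}.
\end{gather*}

\emph{Step 1: the approximate solution.}
The implicit function theorem gives a smooth family $w_b=w-b\varphi+O(b^2)$, with
remainder orthogonal to $\varphi$, such that $Pw_b-w_b^3=c(b)\varphi$. Pairing with
$\varphi$ gives $c(b)\int\varphi^2=3\kappa b^2+O(b^3)$. Define $W$ and $c'$ by
\[
LW=\chi\sum U_i^3+c'\varphi,\qquad \int\varphi W=0 ,
\]
and put $\vartheta=W-S$. Then $L\vartheta=3w^2S-[P,\chi]\sum U_i+c'\varphi$. We have
$w^2U_i\ls k^{-14}U_i+a_i$, $\|U_i\|_3\ls k^{-6}$ and $W^{4,3}\subset C^1$. Also
$|\partial_{a_i}U_i|\ls r_i^{-4}$ and $|\partial_{s_i}U_i|\ls a_ir_i^{-5}$, and
$r_i^{-5}\in L^{4/3}$. Hence
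\begin{equation}\label{theta}
\|\vartheta\|_{C^1}\ls k^{-18},\qquad
\|\partial_{a_i}\vartheta\|_4+a_i^{-1}\|\partial_{s_i}\vartheta\|_4\ls1 .
\end{equation}

Let $u_0=w_b+W$. Then $Pu_0-u_0^3=-\cR+(c(b)+c')\varphi$, where
\[
\cR=3(w_b^2-w^2)W+3w_bW^2+W^3-\chi\sum U_i^3 .
\]
On $D_i$ put $T_i=u_0-U_i$, so that $|T_i|\ls k^{-7}+r_i^2$. Expanding the cubes
gives
\begin{equation}\label{err}
\cR=3U_i^2T_i+O(k^{-14}U_i+k^{-18})\ \text{ on }D_i,\qquad
|\cR|\ls k^{-9}S+k^{-27}\ \text{ off }\textstyle\bigcup D_i .
\end{equation}
For the second bound we used the Cauchy--Schwarz inequality in the form
$(|w_b|+S)S^2\ls k^{-18}\chi\sum a_ir_i^{-6}\ls k^{-12}S$, valid off
$\bigcup D_i$. From \eqref{err} and the preceding bounds,
\begin{equation}\label{norms}
\|\cR\|_{4/3}\ls k^{-25},\qquad \|u_0\|_4\ls k^{1/4},\qquad
\Bigl|u_0^2-w^2-\chi\sum U_i^2\Bigr|\ls k^{-9}+S .
\end{equation}

\emph{Step 2: the linear estimate.}
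Let $Z_{i1}=a_i\partial_{a_i}U_i$, $Z_{i2}=\lambda_i\partial_{s_i}U_i$ and
$Y_{il}=\chi U_i^2Z_{il}$. Suppose that $v$ is $L^2$-orthogonal to $\varphi$ and to
all $Y_{il}$, and that
\[
(P-3u_0^2)v=f+\sum c_{il}Y_{il}+c_0\varphi .
\]
We claim that
\begin{equation}\label{lin}
\|v\|_{H^2}+\max|c_{il}|\ls k\|f\|_{4/3}.
\end{equation}
By \eqref{norms} we may replace $u_0^2$ by $w^2+\chi\sum U_i^2$, since the difference
is $O(k^{-9})$ in $L^2$. Put
\[
g_i=\chi U_i^2\Bigl(3v+\sum_lc_{il}Z_{il}\Bigr),\qquad
\nu=\max_i\bigl(\|\chi U_iv\|_2+|c_{i1}|+|c_{i2}|\bigr).
\]
By H\"older's inequality,
\[
\|g_i\|_{4/3}\ls\nu,\qquad \|g_i\|_1\ls k^{-17}\nu,\qquad
\|g_i\|_{L^{4/3}(M\setminus D_i)}\ls k^{-12}\nu .
\]
Now $v$ is the generalized inverse of $L$ applied to $f+\sum g_i$, so
$\|v\|_{H^2}\ls\|f\|_{4/3}+k\nu$. In the flat chart the kernel of this inverse is
$\Gamma(x-x')+O(|x-x'|^{-1})$. Splitting each $g_j$ into its parts inside and
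outside $D_j$, we find that $v_i=\Gamma*g_i$ satisfies
\[
\|v-v_i\|_{L^4(D_i)}\ls\|f\|_{4/3}+k(k^{-17}d^{-2}+k^{-12})\nu
\ls\varepsilon:=\|f\|_{4/3}+k^{-10}\nu .
\]
Hence $\Delta^2v_i-3U_i^2v_i-\sum_lc_{il}U_i^2Z_{il}=O(\varepsilon)$ in
$L^{4/3}(\R^8)$, and $\int v_iU_i^2Z_{il}=O(\varepsilon)$. The invariant kernel at
the bubble is spanned by $Z_{i1},Z_{i2}$. By scale invariance we get
$\|v_i\|_4+|c_{il}|\ls\varepsilon$. So $\nu\ls\varepsilon$, which gives
$\nu\ls\|f\|_{4/3}$ and proves \eqref{lin}.

By \eqref{norms}, \eqref{lin}, the Fredholm alternative and the contraction
principle, there is a $v$, orthogonal to $\varphi$ and the $Y_{il}$ and depending
smoothly on the parameters, such that $u=u_0+v$ satisfies
\begin{equation}\label{LS}
Pu-u^3=\sum c_{il}Y_{il}+c_*\varphi,\qquad \|v\|_{H^2}+\max|c_{il}|\ls k^{-24}.
\end{equation}
We define $F=\int(\frac14u^4-\frac12uPu)$.

\emph{Step 3: the derivatives of $F$.}
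Let $\mathsf D$ be $a_i\partial_{a_i}$ or $\lambda_i\partial_{s_i}$. Both $\mathsf DW$ and
$\mathsf Dv$ are orthogonal to $\varphi$, and
$\int Y_{jl}\mathsf Dv=-\int v\,\mathsf DY_{jl}$. Thus
\[
\mathsf DF=-\int(Pu-u^3)(\mathsf DW+\mathsf Dv)
=-\sum_{j,l}c_{jl}\Bigl(\int Y_{jl}\mathsf DW-\int v\,\mathsf DY_{jl}\Bigr).
\]
The $2k\times2k$ matrix in brackets is diagonal with fixed positive entries, up to
$O(k^{-12})$ in each entry. So all $c_{jl}$ vanish at a critical point. Then
$0=\partial_bF=c_*\int\varphi^2$, and $u$ is a weak, hence smooth, solution.

Modulo $\varphi$ we have
\[
(P-3u_0^2)\mathsf DW=-3\chi(u_0^2-w^2-U_i^2)\mathsf DU_i-3(u_0^2-w^2)\mathsf D\vartheta .
\]
This is $O(ka_i)$ in $L^{4/3}$, by \eqref{theta}, \eqref{norms} and the bounds
$|\mathsf DU_i|\ls U_i$ and $\min(U_i,U_j)\ls k^{-7}$ for $j\ne i$. The terms of
$\mathsf DF$ which contain $\mathsf Dv$, or are at least quadratic in $v$, are
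$O(k^{-47})$. Therefore
\[
\mathsf DF=\int\cR\,\mathsf DW+O(k^{-23}a_i).
\]
Now let $\partial$ be $\partial_{a_i}$ or $a_i^{-1}\partial_{s_i}$. Then
$\|\partial U_i\|_{L^4(\R^8\setminus D_i)}\ls d^{-3}$. Since
$\lambda_i\gs k^{-10}$, estimates \eqref{theta}--\eqref{norms} yield
\[
\partial F=\int_{D_i}T_i\,\partial(U_i^3)+O(k^{-13}).
\]
In the case of $s_i$ we integrate by parts; the boundary term is
$O(a_i^2d^{-5})$. In both cases $\vartheta$ contributes $O(k^{-18})$. The function
$T_i-\vartheta=w_b+\sum_{j\ne i}U_j$ is $O(k^{5/4})$ in $C^3(D_i)$, and
$\int U_i^3r_i^2\ls a_i\lambda_i^2$. By radial symmetry the integral is the value,
respectively the $s$-derivative, of $T_i-\vartheta$ at $(s_i,0)$, up to
$O(k^{-16})$. Replacing $w_b$ by $w-b\varphi$ and $U_j$ by $\gamma a_jr_j^{-4}$
costs another $O(k^{-16})$. This proves the first part of \eqref{C1}. For the
second, $\partial_bv$ is orthogonal to $\varphi$ and the $Y_{il}$, so
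\begin{align*}
\partial_bF&=-\int(Pu-u^3)\partial_bw_b=(c(b)+c')\int\varphi^2+O(k^{-23})\\
&=3\kappa b^2-\sum a_i\varphi(s_i,0)+O(k^{-23}).
\end{align*}

\emph{Step 4: the pointwise bound.}
At a critical point, $Pv=3u_0^2v+3u_0v^2+v^3+\cR+O(k^{-18})$. Given $x$, let
$\varrho=\frac14\min\{d,\min_i(r_i(x)+\lambda_i)\}$. On the ball of radius
$\varrho$ about $x$ we have $\varrho^2|u_0|\ls1$, and
$\varrho^6(|\cR|+k^{-18})\ls k^{-24}$ by \eqref{err}. The scale invariant norm
$\|v\|_4$ is $O(k^{-24})$. Rescaling to the unit ball and using the interior
estimate for solutions with small $L^4$ norm, we get
$|v(x)|\ls k^{-24}\varrho^{-2}$. If $\varrho=d/4$, this is $O(k^{-18})$. Otherwise
it is $\ls k^{-24}d^2a_i^{-1}U_i(x)\ls k^{-9}U_i(x)$ for some $i$. This proves
\eqref{point}.
\end{proof}

\section{Critical points, positivity and the proof of the main theorem}

We shall minimize in the positions and maximize in the mass ratios. Let $c_6$ be
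the coefficient in \eqref{sextic} for $w$. For $\alpha$ in the open simplex
$\{\alpha_i>0,\ \sum\alpha_i=1\}$ and $z_1<\dots<z_k$, put
\[
E(\alpha,z)=\gamma\sum_{i<j}\frac{\alpha_i\alpha_j}{|z_i-z_j|^4}+c_6\sum_i\alpha_iz_i^6 .
\]
For $k\ge2$ this is proper in $z$ with positive definite Hessian. So it has a
unique minimizer $z(\alpha)$, which is smooth in $\alpha$. Let
$e(\alpha)=E(\alpha,z(\alpha))$ and $E_k=\sup e$.

\begin{lemma}\label{chain}
We have $k^{9/5}\ls E_k\ls k^{9/5}$. For infinitely many $k$, the inequality
$e(\alpha)\ge(1-\frac1{4k})E_k$ implies $\alpha_i\alpha_{i+1}\gs k^{-2}$ for all
$i<k$.
\end{lemma}

\begin{proof}
Take $z_1=0$ and $z_{i+1}-z_i=k^{3/10}(\alpha_i+\alpha_{i+1}+1/k)$. Then
$|z_i|\le3k^{3/10}$ and $\alpha_i\alpha_j|z_i-z_j|^{-4}\le k^{4/5}|i-j|^{-2}$. This
gives the upper bound. If all $\alpha_i=1/k$, half of the points lie in an interval
of length $\ls E^{1/6}$. Their nearest neighbor interactions give
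$E\gs k^3E^{-2/3}$, which is the lower bound.

Since $E_k/k\to\infty$, there are infinitely many $k$ with
$E_k\ge(1+\frac1k)E_{k-1}$, and hence $E_{k-1}\le(1-\frac1{2k})E_k$. Given $\alpha$
and $i$, merge the weights $\alpha_i$ and $\alpha_{i+1}$ and take the minimizer for
these $k-1$ weights. Split the merged point again, moving the first $i$ points to
the left by $t$ and the others to the right by $t$. No old distance decreases, so
by Minkowski's inequality
\[
e(\alpha)\le E_{k-1}+C\alpha_i\alpha_{i+1}t^{-4}+C(tE_k^{5/6}+t^6).
\]
For $t=ck^{-7/10}$ with $c$ small, the last term is at most $E_k/(8k)$. If
$e(\alpha)\ge(1-\frac1{4k})E_k$, it follows that
$\alpha_i\alpha_{i+1}\gs t^4E_k/k\gs k^{-2}$.
\end{proof}

\begin{lemma}\label{crit}
There is a constant $C_0$ such that $F$ has a critical point in $\mathcal P$ for
all large $k$ as in Lemma \ref{chain}.
\end{lemma}

\begin{proof}
Introduce variables $\alpha$, $z$ and $\zeta=(\hat b,\mu)$ by
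\[
a_i=E_k^{-10}\mu\alpha_i,\qquad s_i=E_k^{-1}\mu^{1/10}z_i,\qquad b=E_k^{-5}\hat b .
\]
The function $f(\zeta)=\kappa\hat b^3-\hat b\mu+\mu^{8/5}$ has a critical point
$\zeta_0=(\hat b_0,\mu_0)$ with positive coordinates, given by
$3\kappa\hat b^2=\mu$ and $\hat b=\frac85\mu^{3/5}$. This is where we use
$\kappa>0$. The Hessian there has determinant $\frac15$ and is positive definite.
Restrict $\zeta$ to a small closed disc about $\zeta_0$ on which $f$ is uniformly
convex, and put
\[
G=\frac{E(\alpha,z)}{E_k}-1+\mu_0^{-8/5}\bigl(f(\zeta)-f(\zeta_0)\bigr),\qquad
G_0(\alpha)=\frac{e(\alpha)}{E_k}-1 .
\]
Then $G$ is convex in $(z,\zeta)$, with minimum $G_0(\alpha)\le0$. Let
$\delta=1/(20k)$ and
\[
\mathcal D=\{G_0\ge-5\delta,\ G\le5\delta\}.
\]
By Lemma \ref{chain} this set is compact, $G_0$ attains its maximum $0$, and on
$\mathcal D$
\[
\alpha_i\gs k^{-2},\qquad z_{i+1}-z_i\gs k^{-19/20},\qquad |z_i|\ls k^{19/30},\qquad
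|\zeta-\zeta_0|\ls k^{-1/2}.
\]
Hence $\mathcal D\subset\mathcal P$ for a suitable fixed $C_0$.

Let $Y$ be the vector field with components $(0,z(\alpha)-z,\zeta_0-\zeta)$. Let
$\Psi$ be $\mu_0^{-8/5}E_k^{15}F$ plus a suitable constant. We claim that on
$\mathcal D$
\begin{equation}\label{close}
\Psi=G+o(\delta),\qquad Y\Psi\le\tfrac12(G_0-G)+o(\delta).
\end{equation}
Note that $E_k^{15}$ is of order $k^{27}$, and that $|Ya_i|\ls a_i$,
$|Ys_i|\ls k^{-7/6}$ and $|Yb|\ls k^{-9}$. By \eqref{C1} and the convexity of
$\mathcal P$, the oscillation of $F-F_1$ is $O(k^{-31})$, and so is $Y(F-F_1)$.
Since $\sum a_is_i^6\ls k^{-27}$, replacing $(w-b\varphi)(s_i,0)$ by $c_6s_i^6-b$
changes $F_1$ and $YF_1$ by $O(k^{-27-7/6})$. After these replacements $\Psi$
becomes
\[
G+\bigl((\mu/\mu_0)^{8/5}-1\bigr)(E/E_k-1).
\]
The last term is $O(k^{-3/2})$, and its derivative along $Y$ is
$O(k^{-3/2})+O(k^{-1/2})\,YE/E_k$. By convexity $YE\le0$, $Yf\le0$ and
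$YG\le G_0-G$. This proves \eqref{close}.

Suppose that $\Psi$ has no critical point in $\mathcal D$. Let $\theta$ be a cutoff
function of $G_0$, equal to $1$ for $G_0\ge-3\delta$ and to $0$ for
$G_0\le-4\delta$. By \eqref{close}, the field $-\theta\nabla\Psi+(1-\theta)Y$
strictly decreases $\Psi$ on the compact set
$\mathcal D\cap\{|\Psi|\le2\delta\}$. Multiply it by a cutoff function of $\Psi$
which is supported in $(-2\delta,2\delta)$ and equals $1$ on $[-\delta,\delta]$.
The resulting flow preserves $\mathcal D$, because it is stationary near
$\{G=5\delta\}$ and fixes $\alpha$ where $G_0\le-4\delta$.

In finite time the flow carries the graph
$\{(\alpha,z(\alpha),\zeta_0):G_0(\alpha)\ge-5\delta\}$ into $\{\Psi\le-\delta\}$.
Take the $\alpha$-component and extend it by the identity. We obtain a continuous
map of the closed simplex to itself which fixes the boundary, and is therefore
onto. So some point of $\mathcal D$ has $G_0=0$ and $\Psi\le-\delta$. This
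contradicts \eqref{close}, since $G\ge G_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{crit} and Proposition \ref{red} give a smooth solution $u$ for
infinitely many $k$. We show that $u\gs k^{-12}$. For small $|s|$ put
\[
V(s)=\sum_j\frac{\gamma a_j}{|s-s_j|^4}+(w-b\varphi)(s,0),\qquad
V_i(s)=V(s)-\frac{\gamma a_i}{|s-s_i|^4}.
\]
Then $V_i(s_i)=\partial_{a_i}F_1$ and $V_i'(s_i)=a_i^{-1}\partial_{s_i}F_1$, and
both are $O(k^{-13})$ by \eqref{C1}. Let $s_i$ be the center nearest to $s$, and
put $t=|s-s_i|$. The terms with $j\ne i$ are convex between $s_i$ and $s$. By
\eqref{sextic}, $V_i''(s')\ge cs'^4-Ck^{-9}$ there. Integrating twice gives
\[
V(s)\ge c(k^{-20}t^{-4}+t^6)-Ck^{-9}t^2-Ck^{-13}.
\]
Since $k^{-20}t^{-4}+t^6\gs k^{-8}t^2+k^{-12}$, we conclude that $V\gs k^{-12}$.

Now consider a point where $u\le k^{-9}$. By \eqref{point}, $S+w\ls k^{-9}$ there.
So it is a point $(s,y)$ close to $o$ with $|y|^2\ls k^{-9}$. From
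$U_i\ls k^{-9}$ and $a_i\gs k^{-20}$ we get $\lambda_i^2+r_i^2\gs k^{-11/2}$, and
hence $|s-s_i|^2\gs k^{-11/2}$, for all $i$. Therefore
\[
\sum_j\frac{\gamma a_j}{|s-s_j|^4}\le\bigl(1+Ck^{11/2}(|y|^2+k^{-18})\bigr)S
\le S+Ck^{-7/2}|y|^2+Ck^{-18}.
\]
Using \eqref{point}, \eqref{sextic} and the evenness of $\varphi$ in $y$, we obtain
\[
u(s,y)\ge V(s)+(c-Ck^{-7/2})|y|^2-Ck^{-18}\gs k^{-12}.
\]

Thus $u$ is positive and solves \eqref{eq}. Finally, \eqref{point} gives
$\int_{D_i}u^4\gs1$ for each $i$, so $\operatorname{vol}(M,g_u)\gs k$. It also
gives $u(s_i,0)\gs\lambda_i^{-2}\gs k^{18}$, and $u\ls k^{-11/2}$ on
$\partial D_1$. Hence $\min u\to0$ and $\max u\cdot\min u\gs k^6$.
\end{proof}

\begin{thebibliography}{WYY}

\bibitem[Bo]{Bo} A. Borel, Compact Clifford--Klein forms of symmetric spaces,
Topology 2 (1963), 111--122.

\bibitem[CS]{CS} R. Caju and A. Silva Santos, Multiple blow-up phenomena for
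$Q$-curvature in high dimensions, arXiv:2512.13811.

\bibitem[GKW]{GKW} L. Gong, S. Kim and J. Wei, Compactness and non-compactness
theorems of the fourth- and sixth-order constant $Q$-curvature problems,
arXiv:2502.14237.

\bibitem[GM]{GM} M. Gursky and A. Malchiodi, A strong maximum principle for the
Paneitz operator and a non-local flow for the $Q$-curvature, J. Eur. Math. Soc. 17
(2015), 2137--2173.

\bibitem[HY]{HY} F. Hang and P. Yang, Sign of Green's function of Paneitz
operators and the $Q$ curvature, Int. Math. Res. Not. (2015), 9775--9791.

\bibitem[HR]{HR} E. Hebey and F. Robert, Compactness and global estimates for the
geometric Paneitz equation in high dimensions, Electron. Res. Announc. Amer. Math.
Soc. 10 (2004), 135--141.

\bibitem[JX]{JX} T. Jin and J. Xiong, Asymptotic symmetry and local behavior of
solutions of higher order conformally invariant equations with isolated
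singularities, arXiv:1901.01678.

\bibitem[Jo]{Jo} D. Joyce, Constant scalar curvature metrics on connected sums,
Int. J. Math. Math. Sci. (2003), 405--450.

\bibitem[Li]{Li} M. Li, On the positivity of Yamabe invariant and Paneitz
operator, arXiv:2608.09279.

\bibitem[LX]{LX} Y. Y. Li and J. Xiong, Compactness of conformal metrics with
constant $Q$-curvature. I, Adv. Math. 345 (2019), 116--160.

\bibitem[Ln]{Ln} C.-S. Lin, A classification of solutions of a conformally
invariant fourth order equation in $\R^n$, Comment. Math. Helv. 73 (1998),
206--231.

\bibitem[Ly]{Ly} Y.-J. Lin, Connected sum construction of constant $Q$-curvature
manifolds in higher dimensions, arXiv:1310.0860.

\bibitem[LW]{LW} G. Lu and J. Wei, On a Sobolev inequality with remainder terms,
Proc. Amer. Math. Soc. 128 (2000), 75--84.

\bibitem[MP]{MP} S. Mazumdar and B. Premoselli, Compactness of conformal metrics
with constant $Q$-curvature of higher order, arXiv:2510.00888.

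\bibitem[QR1]{QR1} J. Qing and D. Raske, Compactness for conformal metrics with
constant $Q$ curvature on locally conformally flat manifolds, Calc. Var. Partial
Differential Equations 26 (2006), 343--356.

\bibitem[QR2]{QR2} J. Qing and D. Raske, On positive solutions to semi-linear
conformally invariant equations on locally conformally flat manifolds,
arXiv:math/0509415.

\bibitem[Sc]{Sc} R. Schoen, On the number of constant scalar curvature metrics in
a conformal class, in Differential Geometry, Pitman Monogr. Surveys Pure Appl.
Math. 52, Longman, 1991, 311--320.

\bibitem[WY]{WY} J. Wei and S. Yan, Infinitely many solutions for the prescribed
scalar curvature problem on $S^N$, J. Funct. Anal. 258 (2010), 3048--3081.

\bibitem[WYY]{WYY} J. Wei, H. Yang and R. Yang, Failure of superharmonicity near
an isolated singularity of the critical biharmonic equation, arXiv:2611.05998.

\bibitem[WZ]{WZ} J. Wei and C. Zhao, Non-compactness of the prescribed
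$Q$-curvature problem in large dimensions, Calc. Var. Partial Differential
Equations 46 (2013), 123--164.

\end{thebibliography}

\end{document}
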